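\documentclass[11pt]{article}

\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\res}{res}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{emp}[dfn]{Example}
\newtheorem{cnj}[dfn]{Conjecture}

\newenvironment{prf}{\noindent {\it Proof} \ }{\hfill $\Box$\medskip}
\newenvironment{prfn}[1]{\noindent {\it Proof of #1} \ }{\hfill $\Box$\medskip}

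\begin{document}

\title{Integrable Deformations of Principal Hierarchies\\ and Pixton's Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the integrable Hamiltonian deformations of the principal hierarchy of any $N$-dimensional semisimple Frobenius manifold. No second Hamiltonian structure, tau structure or nonzero dispersion is assumed. The deformations correspond to $N$-tuples of solutions of one explicit system of equations, which does not depend on the manifold. For tau-symmetric deformations this system consists of Pixton's relations on curves of compact type, and its linearization consists of the Faber--Zagier relations. We identify the solutions given by the Hodge hierarchies, and show that Hodge universality fails at zero dispersion.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\M_{g,n}$ denote the Deligne--Mumford space, $\psi_1,\dots,\psi_n$ its cotangent line classes, and $\lambda_j$, ${\rm ch}_j$ the Chern classes and Chern characters of its Hodge bundle. Put
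\beq\label{hodge}
\Lambda=\exp\Big(\sum_{k\ge1}\mathsf{s}_k\,{\rm ch}_{2k-1}\Big).
\eeq
The integrals of $\Lambda$ against $\psi$-classes are governed by the {\it Hodge hierarchy} \cite{BPS,DLYZ}, an integrable deformation of the Riemann hierarchy $v_{t_k}=v^kv_x/k!$. For the special cubic Hodge classes, Liu, Yang, Zhang and Zhou derived a loop equation \cite{LYZZ1} and used it to identify the Hodge hierarchy with the fractional Volterra hierarchy \cite{LYZZ2}.

Such correspondences belong to the program of Dubrovin and Zhang \cite{DZ}. This program asks for all integrable deformations of a given dispersionless hierarchy, and for the reason why moduli spaces of curves control them. In the scalar case the expected answer is the Hodge universality conjecture.

\begin{cnj}[\cite{DLYZ}]\label{cnj}
Every nontrivial tau-symmetric integrable Hamiltonian deformation of the Riemann hierarchy is equivalent to a Hodge hierarchy.
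\end{cnj}

Buryak and Rossi \cite{BR} found a normal form for these deformations. Hern\'andez Iglesias \cite{HI} then proved the conjecture when the dispersion, that is, the $\e^2$-term of the normal form, is nonzero. Without tau-symmetry, Dubrovin \cite{Du} described the scalar deformations up to order $\e^4$, where two arbitrary functions appear. For several components, Yang \cite{Y} treated the order $\e^2$. Bihamiltonian deformations are classified in all orders by central invariants \cite{CPS,DLZ}. In the present paper we treat the Hamiltonian problem in all orders and for any number of components.

Let $M$ be the formal germ of an $N$-dimensional Frobenius manifold at a semisimple point. No Euler vector field is required. We identify $M$ with the formal neighbourhood of $0$ in a vector space $V$, with flat metric $\la\,,\ra$, product $\circ$ and flat unit $e$. Let $u_1,\dots,u_N$ be the canonical coordinates vanishing at $0$. Denote
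\[
\A=\C[[v]][v_x,v_{xx},\dots],\qquad \deg v^{(k)}=k,\qquad
\{H,H'\}=\int\Big\la\frac{\delta H}{\delta v},\p\frac{\delta H'}{\delta v}\Big\ra dx,
\]
where $\p$ is the total $x$-derivative. Let $\g\subset\C[[v]]$ be the span of the Hamiltonian densities of the principal hierarchy \cite{DZ}, including the affine functions.

\begin{dfn}
An {\rm integrable deformation} is a family of commuting functionals
\[
H_f=\int\Big(f+\sum_{m\ge2}\e^mP_{f,m}\Big)dx,\qquad P_{f,m}\in\A,\quad \deg P_{f,m}=m,
\]
depending linearly on $f\in\g$. It is {\rm tau-symmetric} if $\p_eH_f=H_{\p_ef}$ for all $f$. Two deformations are {\rm equivalent} if they are related by the canonical transformation generated by a functional $\sum_{m\ge2}\e^m\int K_m\,dx$ with $K_m\in\A$, $\deg K_m=m-1$.
\end{dfn}

Fixing the bracket is no restriction \cite{Ge}. We exclude terms linear in $\e$; for $N=1$ they are total derivatives. Our form of tau-symmetry is compared with the usual one in Remark~\ref{rmk-tau}.

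We now describe the classifying data. A {\it potential} is a sequence $F=(F_g)_{g\ge1}$ with
\[
F_g\in q_1^{2-2g}\,\C[[\lambda]][q_2/q_1,\,q_3/q_1,\dots].
\]
Here $F_1$ may also contain a constant multiple of $\log q_1$, and is taken up to an additive constant. Put $F_0=0$, and extend every $F_g$, $g\ge0$, to a power series in a further variable $q_0$ by the equation
\beq\label{string}
\frac{\p F_g}{\p\lambda}+\sum_{k\ge0}q_{k+1}\frac{\p F_g}{\p q_k}+\delta_{g,0}\frac{q_0^2}2=0 .
\eeq
The extended $F_0$ is the genus zero Witten--Kontsevich free energy, and it vanishes to third order at $q_0=0$. For $2g-2+n>0$ define the {\it correlators}
\[
\la\tau_{k_1}\cdots\tau_{k_n}\ra_g(\lambda)=\frac{\p^nF_g}{\p q_{k_1}\cdots\p q_{k_n}}\bigg|_{q_k=-\delta_{k,1}} .
\]
Introduce the series
\[
B_0(t)=\sum_{k\ge0}\frac{(6k)!}{(2k)!(3k)!}t^k,\qquad
B_1(t)=\sum_{k\ge0}\frac{1+6k}{1-6k}\frac{(6k)!}{(2k)!(3k)!}t^k,
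\]
and put $b_a(y,z)=y^aB_a\big(z/(576y^3)\big)$ for $a=0,1$.

Fix $k_1,\dots,k_n\ge0$ and $a_1,\dots,a_n\in\{0,1\}$. Take a stable tree $\Gamma$ of total genus $g$ with $n$ legs, and give each vertex a colour $y\in\{\rho,-\rho\}$. The weight of the coloured tree is computed as follows.
\begin{itemize}
\item The $j$-th leg, at a vertex of colour $y$, carries $\psi^{k_j}b_{a_j}(y,\psi)$.
\item A vertex of colour $y$ receives any number $l\ge0$ of extra legs, with a factor $1/l!$. Each carries $\psi\,(1-b_0(y,\psi))$.
\item An edge between vertices of colours $y,y'$ carries the power series
\[
\frac{y+y'-b_0(y,\psi)b_1(y',\psi')-b_1(y,\psi)b_0(y',\psi')}{\psi+\psi'} .
\]
\item At a vertex of genus $h$ and colour $y$, the monomial $\prod\psi_j^{d_j}$ is replaced by $(2y)^{h-1}$ times the value of $\la\prod\tau_{d_j}\ra_h$ at $\lambda-\frac23y^3$.
\end{itemize}
Summing over trees and colourings with the factor $1/|{\rm Aut}\,\Gamma|$, we obtain
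\beq\label{tree}
\mathcal{T}_g(k_1,a_1;\dots;k_n,a_n)\in\C[[\lambda,\rho]][\rho^{-1}].
\eeq

\begin{dfn}
A potential is {\rm admissible} if none of the sums \eqref{tree} contains a negative power of $\rho$.
\end{dfn}

Admissibility is a system of polynomial differential equations in $\lambda$ for the correlators. It has rational coefficients and does not involve $M$. Our main result is the following.

\begin{thm}\label{main}
The equivalence classes of integrable deformations of the principal hierarchy of $M$ are in bijection with the $N$-tuples $(F^{(1)},\dots,F^{(N)})$ of admissible potentials. The same holds modulo $\e^{m+1}$, with potentials and equations truncated to $2g\le m$.
\end{thm}

In particular, the set of classes for $M$ is the $N$-th power of the set of classes for the Riemann hierarchy, and odd powers of $\e$ carry no invariants. For tau-symmetric deformations the equations are well known in geometry.

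\begin{thm}\label{thm-tau}
A class contains a tau-symmetric deformation if and only if all its correlators are independent of $\lambda$. Admissible potentials with this property are the same as systems of numbers $\la\tau_{k_1}\cdots\tau_{k_n}\ra_g$ such that:
\begin{enumerate}
\item[{\rm (i)}] they satisfy the string and dilaton equations, $\la\tau_0^3\ra_0=1$, and for each $g$ they vanish when $\sum(k_j-1)$ is large;
\item[{\rm (ii)}] the multiplicative functional on decorated stable trees defined by them annihilates the compact type part of Pixton's relations $R^d_{g,(a_1,\dots,a_n)}$ of \cite{PPZ}, $3d>g-1+\sum a_j$, multiplied by any monomial in $\psi$-classes.
\end{enumerate}
\end{thm}

For $g\ge2$ let $\mathsf{R}_g$ be the quotient of $\C[\kappa_1,\kappa_2,\dots]$ by the Faber--Zagier relations of genus $g$, which are recalled in Section~\ref{sec-tau}.

\begin{cor}\label{cor-FZ}
The classes of tau-symmetric deformations modulo $\e^{2g+1}$ that are trivial modulo $\e^{2g}$ form the direct sum of $N$ copies of the graded dual of $\mathsf{R}_g$.
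\end{cor}

The corollary shows that one should not expect a simple list of free parameters for all deformations, and we do not give one. We do give two explicit families.

\begin{prp}\label{families}
{\rm (i)} For $N=1$, the double ramification hierarchy \cite{Bu} of the class \eqref{hodge} has the correlators
\beq\label{lambdag}
\la\tau_{k_1}\cdots\tau_{k_n}\ra_g=\int_{\M_{g,n}}\lambda_g\,\Lambda\,\psi_1^{k_1}\cdots\psi_n^{k_n}.
\eeq
{\rm (ii)} Give $q_k$ the weight $k-1$. If $F_1=0$ and every monomial of $F_g$ has weight at most $g/3-3$, then $F$ is admissible, whatever its dependence on $\lambda$.
\end{prp}

The hierarchy in (i) is Miura equivalent to the Hodge hierarchy \cite{BLS}. So (i) locates the hierarchies of \cite{LYZZ1,LYZZ2} in the classification. By (ii), the potential whose only nonzero term of positive genus is $F_9=q_1^{-16}$ defines a nontrivial tau-symmetric deformation that starts at order $\e^{18}$. Hodge hierarchies have $F_1\neq0$. Hence Conjecture~\ref{cnj} is false in the case left open in \cite{HI}.

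The proof studies a solution near a critical point of one of the functions $u_i(x)$. There the stationary phase expansion of the conserved quantities sweeps out a Lagrangian submanifold of Givental's symplectic space, with generating function $F^{(i)}$. The only constraint comes from the collision of two critical points, which is an $A_2$ singularity. The idea that tautological relations express the cancellation of poles at such a collision is due to Pandharipande--Pixton--Zvonkine \cite{PPZ} and Janda \cite{J}. Laplace transforms at critical points are used in a similar way in topological recursion \cite{DOSS}.

\paragraph{Organization of the paper}
Section~\ref{sec-qt} proves quasi-triviality. Section~\ref{sec-pot} attaches potentials to a deformation. Section~\ref{sec-col} analyses collisions and proves Theorem~\ref{main}. The remaining statements are proved in Section~\ref{sec-tau}.

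\section{Quasi-triviality}\label{sec-qt}

In this section we show that an integrable deformation becomes trivial once division by the $u_{i,x}$ is allowed. For scalar equations and for bihamiltonian systems, results of this kind are in \cite{DLZ,Du,LZ}.

Put $\Delta=\prod_iu_{i,x}$ and $\A'=\A[\Delta^{-1}]$. We identify an evolutionary vector field with its value $Q\in V\otimes\A'$ on $v$. Its linearization is denoted by $L_Q$, and $[P,Q]=L_QP-L_PQ$.

Write $\p_i=\p/\p u_i$ and $\eta_i^2=\la\p_i,\p_i\ra$. A function $f$ is a {\it conserved density} if its Hessian $f''$, viewed as an operator, is diagonal in the frame $\p_i$. Denote its eigenvalues by $\mu_i^f$. The flow $X_f=\p\nabla f$ reads $u_{i,t}=\mu_i^fu_{i,x}$, and its linearization is $\p\circ f''$. The space $\g$ consists of conserved densities. For all $i$ and $n\ge1$ it contains an element $u_i^n+O(v^{n+1})$, because the densities of the principal hierarchy can be normalized to have the leading terms $\la a,v\circ\dots\circ v\ra$, $a\in V$.

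\begin{lem}\label{jets}
{\rm (i)} At any point of $M$ with values in a $\C$-algebra, a formal conserved density agrees to any given order with a linear combination of elements of $\g$.

{\rm (ii)} For every $n$ there are finitely many $h\in\g$ and $a_h\in\A'$ of degree $-1$ such that
\beq\label{ah}
\sum_ha_h\,\p^k\mu_i^h=\delta_{k,1},\qquad 0\le k\le n,\quad 1\le i\le N .
\eeq
\end{lem}

\begin{prf}
Conserved densities satisfy Tsarev's equations $\p_j\mu_i=(\mu_j-\mu_i)\p_j\log\eta_i$ for $j\ne i$ \cite{T}. Hence all derivatives of $f$ of order at least two are $\C[[v]]$-linear combinations of the functions $\p_i^k\mu_i^f$. On the densities $u_j^{l+2}+\dots$, $l\le n$, the functions $\p_i^k\mu_i$, $k\le n$, form a matrix that is triangular and invertible at $v=0$. It is therefore invertible over $\C[[v]]$. This gives (i). It also gives (ii), since $\p^k\mu_i$ equals $u_{i,x}^k\p_i^k\mu_i$ plus a combination of the $\p_j^l\mu_j$ with $l<k$.
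\end{prf}

Consider an expression that is $\A'$-linear in the $\p^k\mu_i^h$, $k\le n$. By \eqref{ah}, applying $\sum_ha_h$ to it amounts to substituting $\mu_i^h=x$ and then setting $x=0$. In this way $X_h$ becomes the scaling flow $xv_x$, with linearization $\p\circ x$. Thus, for $n$ large,
\beq\label{euler}
\sum_ha_h\,{\rm Lie}_{X_h}Z=(d-1)Z
\eeq
for every vector field $Z$ of degree $d$. The same holds for a bivector $Z=\sum Z_k\p^k$ with $\deg Z_k=d-k$.

Call $Y\in V\otimes\A'$ {\it closed} if $L_Y=L_Y^*$.

\begin{lem}\label{closed}
A vector field $Q$ of degree $m\ge2$ preserves the bracket if and only if $Q=\p Y$ with $Y$ closed.
\end{lem}

\begin{prf}
The condition is $L_Q\p+\p L_Q^*=0$. Applying it to constant vectors shows that the components of $Q$ have zero variational derivative. So every variation of $Q$ is a total derivative. For $\delta v=xv_x$ this gives $x\p Q+mQ=\p(xA+B)$ with $A,B\in V\otimes\A'$. Hence $A=Q$ and $(m-1)Q=\p B$. For $Q=\p Y$ the condition becomes $\p(L_Y-L_Y^*)\p=0$.
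\end{prf}

Let $\G'$ be the group of transformations $\exp(\sum_{m\ge2}\e^m\p Y_m)$ with $Y_m$ closed of degree $m-1$. Let $\G$ be the subgroup with $Y_m\in V\otimes\A$. The variational complex of $\A$ is exact \cite{O}, so $\G$ is the group of equivalences. From now on the dependent variable of the deformed hierarchy is called $w$.

\begin{prp}\label{qt}
For each integrable deformation there is a unique $\Phi\in\G'$ such that $v=\Phi(w)$ transforms its flows into the flows $X_f$.
\end{prp}

\begin{prf}
Uniqueness follows from \eqref{euler}. Suppose that an element of $\G'$ brings the flows to the form $X_f+\e^mZ_f+\dots$, with $m\ge2$. The fields $Z_f$ preserve the bracket, have degree $m+1$, and have jet order bounded independently of $f$. Commutativity gives $[X_f,Z_h]=[X_h,Z_f]$. So by \eqref{euler},
\[
mZ_f=\sum_ha_h[X_f,Z_h].
\]
Thus $Z_f$ is a fixed $\A'$-linear expression in finitely many $\p^k\mu_i^f$, and this expression vanishes for $\mu_i^f=1$.

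Now take $n$ larger and put $Q=\sum a_hZ_h$. Then
\beq\label{homotopy}
[X_f,Q]=mZ_f+\sum_hX_f(a_h)Z_h-f''\sum_h(\p a_h)Z_h .
\eeq
Applying $\p$ to \eqref{ah} gives $\sum(\p a_h)\p^k\mu_i^h=-\delta_{k,0}$, so the last sum vanishes. The relation $[X_f,X_h]=0$ reads
\[
X_f(\mu_i^h)=X_h(\mu_i^f)+\mu_i^f\p\mu_i^h-\mu_i^h\p\mu_i^f ,
\]
and for $\mu^h=x$ its right side is $\mu_i^f$. Applying $X_f$ to \eqref{ah} therefore gives $\sum X_f(a_h)\p^k\mu_i^h=-\p^k\mu_i^f$. So the first sum in \eqref{homotopy} is $-Z_f$, and
\[
[X_f,Q]=(m-1)Z_f .
\]
The Lie derivative of the bracket along $Q$ has degree $m+1$ and is invariant under all $X_f$. It vanishes by \eqref{euler}. By Lemma~\ref{closed}, a multiple of $\e^mQ$ generates an element of $\G'$ that removes all $Z_f$. The proposition follows by induction.
\end{prf}

\section{The potentials of a deformation}\label{sec-pot}

In this section we define the potentials $F^{(i)}$ and prove that they determine the deformation up to equivalence.

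A {\it curve} $w(x)$ over a $\C$-algebra $K$ is a homomorphism of differential algebras $\A\to K[[x]]$. It is a {\it Morse curve of type $i$} if, at $x=0$, the function $u_{i,x}$ vanishes while $u_{i,xx}$ and the $u_{j,x}$, $j\ne i$, are invertible. The universal such curve is defined over
\[
K_i=\A[u_{i,xx}^{-1},\,u_{j,x}^{-1}\ (j\ne i)]/(u_{i,x}).
\]
We adjoin $\sqrt{u_{i,xx}}$ when needed. A {\it perturbation} of $w$ is a series $v=w+\cdots$ in $\e$, and possibly in other formal parameters, whose higher coefficients lie in $V\otimes K((x))$. Functions of $v$ are defined by Taylor's formula. For example, $\Phi(w)$ is a perturbation for every $\Phi\in\G'$.

Consider the conditions
\beq\label{moment}
\res f(v)\,dx=0,\qquad f\in\g .
\eeq
By Lemma~\ref{jets}(i) they imply the same equations for all formal conserved densities at $w(0)$.

\begin{lem}\label{poly}
An element $\Phi\in\G'$ comes from an integrable deformation if and only if $\Phi(w)$ satisfies \eqref{moment} for all Morse curves $w$.
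\end{lem}

\begin{prf}
The pull-back of $X_f$ has the Hamiltonian $H_f=\int f(\Phi(w))dx$. We must decide when $\delta H_f/\delta w$ lies in $V\otimes\A[[\e]]$, that is, when it has no pole along any Morse curve. The variation of $\res f(\Phi(w))dx$ along $\delta w\in V[[x]]$ is $\res\la\delta H_f/\delta w,\delta w\ra dx$. So there is no pole exactly when the residue is constant. Its coefficient of $\e^m$ has degree $m-1>0$, so the constant can only be zero.
\end{prf}

By Givental's theorem \cite{G1} there are series $R_j(z)=\sum_{k\ge0}\xi_{j,k}z^k$ of vector fields on $M$, with $\xi_{j,0}=\p_j/\eta_j$, such that
\beq\label{R}
d\big(e^{-u_j/z}R_j\big)=-z^{-1}\,dv\circ e^{-u_j/z}R_j,\qquad \la R_j(z),R_l(-z)\ra=\delta_{jl}.
\eeq
We fix them once and for all; the bijection of Theorem~\ref{main} depends on this choice. For the Riemann hierarchy we take $R_1=1$. Put
\[
\theta_j(v;z)=-z\,e^{-u_j/z}\la R_j(z),e\ra,\qquad\text{so that}\qquad\nabla\theta_j=e^{-u_j/z}R_j .
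\]

Let $v$ be a perturbation of a Morse curve $w$ of type $i$. Write $\lambda=u_i(w(0))$ and $u_i(v)=\lambda+\zeta^2/2$. Define the formal Gaussian integral by
\[
\int_\gamma e^{-u_i/z}\zeta^{2k}d\zeta=e^{-\lambda/z}(2k-1)!!\,z^k,\qquad
\int_\gamma e^{-u_i/z}\zeta^{2k+1}d\zeta=0,\qquad k\in\Z .
\]
It vanishes on exact forms. Consequently it may also be computed by expanding around $w$ and using the coordinate $\zeta$ of $w$. Set
\[
J(v)=\int_\gamma\theta_i(v;z)\,dx,\qquad \Omega(J,J')=\res_{z=0}J(-z)J'(z)\,dz .
\]
For $v=w$ we have $e^{\lambda/z}J=q_1z+q_2z^2+\cdots$ with $q_1=-\eta_i/\sqrt{u_{i,xx}}$.

To relate $\Omega$ to the Poisson bracket we use the following device. A {\it chain of type $j$} along $v$ is a sequence of functions $\phi=(\phi_k)_{k\in\Z}$ with
\[
d\phi_{k+1}=-\phi_k\,du_j,\qquad \phi_k\to0\quad(k\to+\infty).
\]
Put $T\phi=\sum_{k\ge0}\xi_{j,k}\phi_k$. For a chain of type $i$ put $\hat\phi=\int_\gamma e^{-u_i/z}d\phi_0$, and for the other types put $\hat\phi=0$.

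\begin{lem}\label{chain}
For chains $\phi,\phi'$ of types $j,l$, the form $\la T\phi',dT\phi\ra-\delta_{jl}\,\phi_0'\,d\phi_0$ is exact. The variation $\delta v=\p T\phi$ changes $J$ by $\hat\phi$.
\end{lem}

\begin{prf}
Write $\la R_j(z),R_l(z')\ra=\delta_{jl}+(z+z')U(z,z')$ and $E=e^{-u_j/z-u_l/z'}$. Differentiating $\la R_j,R_l\ra E$ by means of \eqref{R} gives
\[
\big\la e^{-u_l/z'}R_l(z'),\,d(e^{-u_j/z}R_j(z))\big\ra=-\delta_{jl}\,z^{-1}E\,du_j+d(z'UE).
\]
The substitutions $z^ke^{-u_j/z}\mapsto\phi_k$ and $z'^ke^{-u_l/z'}\mapsto\phi'_k$ commute with $d$. Making both gives the first claim. Making only the first, with $l=i$, gives the second claim, because $\delta J=\int_\gamma\la\nabla\theta_i,dT\phi\ra$.
\end{prf}

We need two families of chains:
\begin{align*}
&\text{even, of any type }j: && \phi_k=\frac{(u_j(w(0))-u_j)^{k+n}}{(k+n)!},&& n\ge0,\\
&\text{odd, of type }i: && \phi_k=(-1)^k\frac{\zeta^{2k+2n+1}}{(2k+2n+1)!!},&& n\in\Z .
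\end{align*}
In the first line $\phi_k=0$ for $k+n<0$. For an even chain, $\hat\phi=0$, and $T\phi$ is the gradient of the coefficient of $z^{-n}$ in $e^{u_j(w(0))/z}\theta_j$. These coefficients and the constants span topologically all formal conserved densities at $w(0)$. For an odd chain, $\hat\phi=e^{-\lambda/z}z^n$. A check on monomials shows that, for $\phi$ odd and any Laurent series $\sum\alpha_kz^k$ of one-forms with bounded pole order,
\beq\label{pair}
\res\sum_k\phi_k\alpha_k=\Omega\Big(\int_\gamma e^{-u_i/z}\sum_k\alpha_kz^k,\ \hat\phi\Big).
\eeq
Along $w$, the vectors $T\phi$ for the even and odd chains with $n\ge0$ have leading terms proportional to $x^k\xi_{j,0}$, each pair $(k,j)$ occurring once. So they form a topological basis of $V[[x]]$.

\begin{lem}\label{darboux}
Let $v$ satisfy \eqref{moment}, and let $\delta v=\p X$, $\delta'v=\p X'$ be variations preserving \eqref{moment}. Then $\res\la X',dX\ra=\Omega(\delta J,\delta'J)$.
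\end{lem}

\begin{prf}
Preserving \eqref{moment} means that $\res\la T\phi,dX\ra=0$ for all even $\phi$. By Lemma~\ref{chain} this holds for $X=T\phi'$ with $\phi'$ even or odd.

Conversely, every such $X$ is a convergent sum of these vectors. It suffices to check this at $v=w$ and then proceed order by order. Let $X=x^{-k}\sum c_j\xi_{j,0}+\cdots$ with $k>0$. Pairing with even chains gives $c_j=0$ for $j\ne i$, and also $c_i=0$ if $k$ is even. If $k$ is odd, subtracting a multiple of $T\phi'$ with $\phi'$ odd lowers the order of the pole. We end with an element of $V[[x]]$.

For $X=T\phi$ and $X'=T\phi'$ the assertion follows from Lemma~\ref{chain} and \eqref{pair}.
\end{prf}

Let $F$ be a potential and $\mathbf{F}=\sum_{g\ge0}\e^{2g}F_g$. We say that $v$ is {\it of class $F$} if it satisfies \eqref{moment} and
\beq\label{graph}
e^{\lambda/z}J(v)=\sum_{k\ge0}q_kz^k+\sum_{k\ge0}(-z)^{-k-1}\frac{\p\mathbf{F}}{\p q_k}(\lambda,q).
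\eeq
The right side describes a Lagrangian submanifold for $\Omega$. By \eqref{string}, condition \eqref{graph} is unchanged by a formal shift of $\lambda$. Hence it does not matter whether a pole-free perturbation of $w$ is regarded as a perturbation or as a new Morse curve with a displaced critical point. The condition is also invariant under $\zeta\mapsto-\zeta$ and under simultaneous scaling of $x$ and $\e$. Every Morse curve is of class $F$ modulo $\e^2$.

\begin{lem}\label{defect}
Let $\Phi\in\G'$, and let $w$ be the universal Morse curve of type $i$. Suppose that $\Phi(w)$ is of class $F$ modulo $\e^m$. Then there is a unique $Y\in V\otimes x^{-1}K_i[x^{-1}]$ such that $\Phi(w)-\e^m\p Y$ is of class $F$ modulo $\e^{m+1}$. This property persists if a pole-free term is added to $Y$. The one-form
\[
\beta(\delta w)=\res\la X,dY\ra,\qquad \delta w=\p X,\quad X\in V[[x]],
\]
on the space of Morse curves with movable critical point is closed and has degree $m-2$.
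\end{lem}

\begin{prf}
The equations \eqref{moment} and \eqref{graph} are indexed by the even chains and by the odd chains with $n\ge0$. Adding $\e^m\p Y$ to $v$ changes the error in the equation indexed by $\phi$ by $\e^m\res\la T\phi,dY\ra$. For odd $\phi$ this follows from \eqref{pair}; the change of the $q_k$ does not contribute, since $F_0$ vanishes to third order at $q_0=0$.

The errors of $\Phi(w)$ at order $\e^m$ therefore define a linear functional on $V[[x]]$. Only finitely many of them are nonzero. The functional vanishes on constant vectors, because $\Phi(w)-w$ is a total derivative. So it equals $\res\la\,\cdot\,,dY\ra$ for a unique polar part $Y$. Uniqueness gives the degree, and shows that $Y$ does not involve $\sqrt{u_{i,xx}}$.

Consider the two-form $\omega=\res\la X',dX\ra$. It vanishes on pole-free variations. It is preserved by the flow of $\p Y'$ for any closed $Y'$, since then $\dot X=L_{Y'}\p X$ with $L_{Y'}$ self-adjoint. So its pull-back under $w\mapsto\Phi(w)$ is zero. Its pull-back under $w\mapsto\Phi(w)-\e^m\p Y$ is therefore $\pm\e^md\beta$ modulo $\e^{m+1}$. This vanishes by Lemma~\ref{darboux} and \eqref{graph}.
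\end{prf}

\begin{prp}\label{inv}
For each integrable deformation there are unique potentials $F^{(1)},\dots,F^{(N)}$ such that $\Phi(w)$ is of class $F^{(i)}$ for all Morse curves $w$ of type $i$. Two deformations are equivalent if and only if they have the same potentials.
\end{prp}

\begin{prf}
Suppose the $F_g$ with $2g<m$ have been found, and apply Lemma~\ref{defect} with the remaining $F_g$ equal to zero. By Lemma~\ref{poly}, $\beta$ vanishes on $\p T\phi$ for all even $\phi$. By Lemma~\ref{chain} these vectors span the kernel of the differential of $w\mapsto J(w)$. Hence $\beta$ is a combination of $d\lambda,dq_1,dq_2,\dots$.

For $k\ge1$ the function $q_{k+1}/q_1$ is a nonzero multiple of $u_i^{(2k+2)}/u_{i,xx}^{k+1}$, plus terms involving only lower derivatives of $u_i$ and the jets of the other $u_j$. So $\lambda,q_1^{-2},q_2/q_1,\dots$ can replace $u_i,u_{i,xx},u_i^{(4)},\dots$ in the coordinate system of $K_i$. Since $\beta$ is closed, its coefficients depend on these coordinates only.

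The form $\beta$ is homogeneous of degree $2-m$ in $q$, and it is even in $q$. So it is zero for odd $m$. For $m=2g$ it equals $dF_g$ for a unique $F_g$ of the form allowed in a potential. By the description of the errors in Lemma~\ref{defect}, this $F_g$, and no other, makes \eqref{graph} hold modulo $\e^{m+1}$.

An equivalence replaces $\Phi$ by $\Phi\circ\Psi$ with $\Psi\in\G$. Since $\Psi(w)$ has no poles, the potentials do not change. Conversely, let $\Phi$ and $\Phi'$ have the same potentials, and let $\Phi'=\Phi+\e^m\p Y'+\cdots$. By the uniqueness in Lemma~\ref{defect}, $Y'$ has no pole along any Morse curve. So $Y'\in V\otimes\A$, and it can be removed by an element of $\G$. Induction on $m$ completes the proof.
\end{prf}

\section{Collision of critical points}\label{sec-col}

In this section we show that the potentials arising from deformations are exactly the admissible ones.

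We first explain the origin of the sums \eqref{tree}. Let $u=y^3/3-sy+\lambda$ with $s=\rho^2$. The Gaussian integrals at the two critical points are the asymptotic series of the Airy function and its derivative:
\[
I_a^\pm(z)=\int_{\gamma_\pm}e^{-u/z}y^a\,dy=e^{-(\lambda-\frac23y^3)/z}\,(2y)^{-1/2}\,b_a(y,z)\Big|_{y=\pm\rho},\qquad a=0,1 .
\]
They satisfy the Wronskian identity $\sum_\pm I_a^\pm(-z)I_b^\pm(z)=\delta_{a+b,1}$. So the formulae
\beq\label{airy}
J_\pm=c^0I_0^\pm+c^1I_1^\pm,\qquad c^a(z)=\sum_\pm I_{1-a}^\pm(-z)J_\pm(z)
\eeq
define mutually inverse symplectic maps.

We use the tree level of Givental's formula \cite{G2}, which is the following statement. Let $I(z)$ be a matrix power series with $I(-z)^tI(z)=\eta$ constant and invertible. Then the preimage under $I$ of the graph of $d\mathbf{F}$ is the graph of $d\mathbf{S}$, where $\mathbf{S}(c)$ is a sum over trees. The vertices carry the derivatives of $\mathbf{F}$ at $q=Ic$, and the edges carry
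\[
\frac{1-I(\psi)\eta^{-1}I(\psi')^t}{\psi+\psi'} .
\]

Apply this to \eqref{airy}, with the exponential factors removed. We find that $J_+$ and $J_-$ both satisfy \eqref{graph} if and only if
\beq\label{graphS}
c^a(z)=\sum_{k\ge0}c_k^az^k+\sum_{k\ge0}(-z)^{-k-1}\frac{\p\mathbf{S}}{\p c_k^{1-a}},\qquad \mathbf{S}=\sum_{g\ge0}\e^{2g}S_g .
\eeq
By the homogeneity of the $F_g$, the derivatives of $S_g$ at $(c^0,c^1)=(-z,0)$ are the sums \eqref{tree}.

The tree formula also shows that $S_0$ vanishes to third order at $c_0^0=c_0^1=0$. Each $\p S_g/\p c_k^a$ is a power series in $c_0^0,c_0^1$. Its coefficients are polynomials over $\C[[\lambda,\rho]][\rho^{-1}]$ in the $c_l^b$, $l\ge1$, and in $D^{-1}$, where
\[
D=(c_1^0)^2-s\,(c_1^1)^2 .
\]
Thus $F$ is admissible if and only if these polynomials contain no negative power of $\rho$. This can be tested on their Taylor expansions at any point with coordinates in $\C[[\lambda,\rho]]$ at which $D$ is a unit.

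Next we consider curves with two nearby critical points. Let $B$ be a complete regular local $\C$-algebra. A {\it collision} is a curve $w$ over $B$ such that $\Delta$ is a unit times $(x-p_1)(x-p_2)$, where $p_1\ne p_2$ lie in the maximal ideal. Over $B[(p_1-p_2)^{-1}]$ it is a Morse curve at both points. Let $n_j\in\{0,1,2\}$ be the number of critical points of type $j$. After a finite \'etale extension of $B$, there is for each $j$ a coordinate $y\in B[[x]]$ with
\[
u_j=y+\lambda,\qquad u_j=y^2/2+\lambda,\qquad u_j=y^3/3-sy+\lambda
\]
for $n_j=0,1,2$ respectively. If $n_j=1$, the coefficient $q_1$ of $w$ is a unit. If $n_j=2$, then $D$ is a unit, because $c_1^0\pm\rho c_1^1$ are the values of $-\eta_j\,dx/dy$ at the critical points.

We consider perturbations $v$ of $w$ with coefficients in $B[[x]][\Delta^{-1},(p_1-p_2)^{-1}]$. We call $v$ {\it integral} if $(p_1-p_2)^{-1}$ is not needed. For example, $\Phi(w)$ is integral. From now on $\res$ denotes the sum of the residues at $p_1$ and $p_2$.

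Let $\phi$ be a chain of type $j$ along $w$, with $\phi_k\in B[[x]]$ for large $k$ and $\phi_k\to0$ $x$-adically. Expand $\theta_j(v;z)\,dx=e^{-u_j(w)/z}\sum_k\alpha_kz^k$ and define
\[
W_\phi(v)=\res\sum_k\phi_k\alpha_k .
\]
At each order of the perturbation, $k$ is bounded below and the poles of the $\alpha_k$ have bounded order. So the sum converges in the topology of $B$, with bounded denominators. Clearly $W_\phi(v)$ has coefficients in $B$ up to any order to which $v$ is integral. Moreover
\beq\label{varW}
W_\phi(v+\e^m\p Y)=W_\phi(v)+\e^m\res\la T\phi,dY\ra+O(\e^{m+1}).
\eeq

\begin{lem}\label{W}
If $v$ satisfies \eqref{moment} at each critical point, then $W_\phi(v)$ is the sum of $\Omega(J(v),\hat\phi)$ over the critical points of type $j$.
\end{lem}

\begin{prf}
Write $u=u_j(w)$, and let $p$ be one of the two points. If $p$ has type $j$, split $\phi_k=o_k+e_k$ into its odd and even parts in $\zeta$. Otherwise put $e_k=\phi_k$. By \eqref{pair} the odd part contributes $\Omega(J,\hat\phi)$.

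Each $e_k$ is a power series in $u-u(p)$, since this holds for large $k$ and $e_{k-1}=-de_k/du$. Hence
\[
e_k=\sum_{n\le k}e_n(p)\,\frac{(u(p)-u)^{k-n}}{(k-n)!}.
\]
So the even part contributes $\sum_ne_n(p)\,r_n$, where $r_n$ is the coefficient of $z^n$ in $\res_p e^{u(p)/z}\theta_j(v;z)\,dx$. All $r_n$ vanish by \eqref{moment}.
\end{prf}

For $0\le b<n_j$ and $n\in\Z$, let $\phi^{b,n}$ be the chain of type $j$ with $\phi_{-n}=y^{b+1}/(b+1)$, whose later terms are obtained by integrating from $x=0$. Integration by parts gives
\[
\hat\phi^{b,n}=(-z)^n\int_\gamma e^{-u_j/z}y^b\,dy .
\]
Under the hypothesis of Lemma~\ref{W} we obtain
\beq\label{coef}
W_{\phi^{b,n}}(v)=-[z^{-n-1}]\begin{cases}e^{\lambda/z}J(v),& n_j=1,\\ c^{1-b}(z),& n_j=2.\end{cases}
\eeq

\begin{prp}\label{nec}
The potentials of an integrable deformation are admissible.
\end{prp}

\begin{prf}
Take $B=\C[[\lambda,\rho]]$ and the collision $w$ given by $u_i=x^3/3-\rho^2x+\lambda$ and $u_j=x$ for $j\ne i$. Let $\tilde w$ be a perturbation with coefficients in $B[[x]]$, depending on $\e$ and on formal parameters $t_k^a$. Then $v=\Phi(\tilde w)$ is integral and of class $F^{(i)}$ at both points. By \eqref{coef}, its series $c^a(z)$ have coefficients in $B$.

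By Lemma~\ref{chain}, the variation $\delta w=\p T\phi^{b,n}$ with $n\ge0$ changes $c^b$ by $(-z)^n$ and leaves $c^{1-b}$ fixed. We can therefore choose $\tilde w$, order by order, so that $c_k^a(v)=c_k^a(w)+t_k^a$ for all $k\ge0$. Now \eqref{graphS} shows that the Taylor expansion of $\p\mathbf{S}/\p c_k^a$ at $c(w)$ has coefficients in $B$. This is admissibility.
\end{prf}

For the converse, fix admissible potentials $F^{(i)}$ and an element $\Phi\in\G'$. Assume that $\Phi(w)$ is of class $F^{(i)}$ modulo $\e^m$ for all $i$ and all Morse curves $w$ of type $i$. Lemma~\ref{defect} attaches a polar part to each Morse point.

\begin{lem}\label{integral}
For any collision $w$, the sum $Y$ of the polar parts at $p_1$ and $p_2$ lies in $V\otimes B[[x]][\Delta^{-1}]$.
\end{lem}

\begin{prf}
The perturbation $v=\Phi(w)-\e^m\p Y$ is integral modulo $\e^m$. It is of the required class modulo $\e^{m+1}$ at both points. For each $j$ and $n\ge0$ consider the chains $\phi^{b,n}$, and also the chain defined in the same way by $\phi_{-n}=1$. Modulo the maximal ideal of $B$, their terms $\phi_0$ have every order of vanishing exactly once. So the vectors $T\phi$ form a topological basis of $V\otimes B[[x]]$.

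We claim that for these chains $W_\phi(v)$ has coefficients in $B$ modulo $\e^{m+1}$. If $\phi_{-n}=1$, then $\hat\phi=0$ and $W_\phi(v)=0$. Otherwise, by \eqref{coef}, \eqref{graph} and \eqref{graphS}, $W_\phi(v)$ is $\pm\p\mathbf{F}/\p q_n$ or $\pm\p\mathbf{S}/\p c_n^b$, evaluated at the coefficients $q_k$ or $c_k^a$ of $v$. These coefficients lie in $B$ modulo $\e^m$, by \eqref{coef} with negative $n$. Their terms of order $\e^m$ do not contribute, since $F_0$ and $S_0$ vanish to third order. Admissibility now gives the claim, because $q_1$ and $D$ are units.

Since $\Phi(w)$ is integral, \eqref{varW} gives $\res\la X,dY\ra\in B$ for all $X\in V\otimes B[[x]]$. The residue pairing on $B[[x]]/(\Delta^k)$ is perfect, and the lemma follows.
\end{prf}

\begin{lem}\label{cousin}
There is a closed $\widetilde Y\in V\otimes\A'$ of degree $m-1$ whose polar part along every Morse curve is the one given by Lemma~\ref{defect}.
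\end{lem}

\begin{prf}
A curve whose jet at $x=0$ is close to the divisor $u_{i,x}=0$ has a critical point $p=-u_{i,x}/u_{i,xx}+\cdots$, which is a power series in $u_{i,x}$. Evaluate at $x=0$ the polar part attached to $p$. The result is a Laurent series in $u_{i,x}$; let $Y_i$ be its principal part. By translation invariance, an element of $V\otimes\A'$ has the required polar parts if and only if its principal parts are $Y_1,\dots,Y_N$.

The $Y_i$ involve jets of order at most some $n\ge3$. Let $\A_n$ be the corresponding regular noetherian ring, and set the higher jets equal to zero. For large $k$ the elements $\Delta^kY_i$ together define a $V$-valued element of the total ring of fractions of $\A_n/(\Delta^k)$. In codimension one it can have poles only at the primes $(u_{i,x},u_{i,xx})$ and $(u_{i,x},u_{j,x})$.

Complete $\A_n$ at such a prime. After a finite flat extension, the tautological curve over this ring is a collision. By Lemma~\ref{integral}, $Y|_{x=0}$ lies in $V\otimes B[\Delta^{-1}]$, and it has the prescribed principal parts. So there is no pole at this prime. The ring $\A_n/(\Delta^k)$ is Cohen--Macaulay, so our element is regular everywhere. Lifting it to $\A_n$, dividing by $\Delta^k$ and taking the component of degree $m-1$, we obtain $\widetilde Y$ with the required polar parts.

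It remains to make $\widetilde Y$ closed. We have $\beta(\delta w)=-\res\la\delta w,\widetilde Y\ra dx$. Thus $d\beta=0$ says that
\[
\res\big\la\delta'w,(L_{\widetilde Y}-L_{\widetilde Y}^*)\delta w\big\ra dx=0
\]
for all pole-free variations of Morse curves. So the closed functional two-form $L_{\widetilde Y}-L_{\widetilde Y}^*$ has coefficients in $\A$. By exactness of the variational complex \cite{O}, it equals $L_{Y'}-L_{Y'}^*$ for some $Y'\in V\otimes\A$ of degree $m-1$. We replace $\widetilde Y$ by $\widetilde Y-Y'$.
\end{prf}

We can now prove the main theorem.

\smallskip

\begin{prfn}{Theorem~\ref{main}}
Propositions~\ref{inv} and~\ref{nec} give an injective map from classes of deformations to $N$-tuples of admissible potentials. Let such a tuple be given. The identity transformation satisfies the assumption made before Lemma~\ref{integral} with $m=2$. If $\Phi$ satisfies it for $m$, then by Lemma~\ref{cousin} the transformation $\Phi\circ\exp(-\e^m\p\widetilde Y)$ satisfies it for $m+1$. In the limit we obtain $\Phi\in\G'$ such that $\Phi(w)$ is of class $F^{(i)}$ for all Morse curves of type $i$. By Lemma~\ref{poly}, $\Phi$ comes from an integrable deformation, and this deformation has the given potentials.

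Every step was carried out order by order in $\e$. Up to order $\e^m$ we used only the $F_g$ and $S_g$ with $2g\le m$. This proves the truncated statement as well.
\end{prfn}

\section{The tau-symmetric case}\label{sec-tau}

In this section we identify the equations for tau-symmetric deformations with tautological relations, and we construct the two families of solutions.

\begin{rmk}\label{rmk-tau}
The usual definition of tau-symmetry \cite{DLYZ} asks for densities with $\{h_{\alpha,k-1},H_{\beta,l}\}=\{h_{\beta,l-1},H_{\alpha,k}\}$, where $H_{1,0}$ generates translations, the $H_{\alpha,-1}$ are Casimirs, and the index $1$ refers to $e$. If $\p_eH_{\beta,l}=H_{\beta,l-1}$, then $h_{\beta,l-1}=\delta H_{\beta,l}/\delta w^1$ are such densities. Conversely, let such densities be given, without terms linear in $\e$, and write $h_{1,-1}=\la e,w\ra+\p r$. The identity with $(\alpha,k)=(1,0)$ integrates to
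\[
H_{\beta,l-1}=\p_eH_{\beta,l}+\Big\{\int r\,dx,\,H_{\beta,l}\Big\}.
\]
Since $\p_e$ is surjective on $\A$, a canonical transformation removes $r$ order by order. For $N=1$ see also \cite[Section~3.1]{BR}.
\end{rmk}

\begin{prfn}{Theorem~\ref{thm-tau}}
For a tau-symmetric deformation, the vector field $\Phi_*\p_e-\p_e$ commutes with all $X_f$. It vanishes by \eqref{euler}, so $\Phi$ commutes with $\p_e$. By \eqref{R}, a formal shift $v\mapsto v+ae$ multiplies $J$ by $e^{-a/z}$ and increases $\lambda$ by $a$. So the left side of \eqref{graph} is unchanged. By the uniqueness in Proposition~\ref{inv}, the correlators do not depend on $\lambda$.

Conversely, suppose they do not. In the proof of Theorem~\ref{main}, assume inductively that $\Phi$ commutes with $\p_e$. Then the polar parts are invariant under $\p_e$. So $\p_e\widetilde Y$ is closed and lies in $V\otimes\A$. It is therefore of the form $\p_eY'$ with $Y'\in V\otimes\A$ closed, and we use $\widetilde Y-Y'$ in place of $\widetilde Y$. The limit $\Phi$ commutes with $\p_e$, and the deformation is tau-symmetric.

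For correlators independent of $\lambda$, equation \eqref{string} is the string equation, and the homogeneity of $F_g$ is the dilaton equation. Polynomiality of $F_g$ is the vanishing condition in (i). Such numbers assign values to monomials in $\psi$- and $\kappa$-classes by the usual push-forward formula, and to decorated trees by multiplying over the vertices.

Write the colours as $y=\pm\rho$. The leg, edge and vertex factors of \eqref{tree} then become those in the definition of $R_{g,(a_1,\dots,a_n)}$ in \cite{PPZ}, read as a formal sum of decorated graphs. The argument of the series is rescaled by $-1/(576\rho^3)$, and summing over the signs imposes the parity condition of \cite{PPZ} at each vertex. Hence the coefficient of $\rho^{\,g-1+\sum a_j-3d}$ in \eqref{tree} is a nonzero multiple of the value of the tree part of $\psi_1^{k_1}\cdots\psi_n^{k_n}R^d_{g,(a_1,\dots,a_n)}$. The exponent is negative exactly when $3d>g-1+\sum a_j$.
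\end{prfn}

The next lemma reduces the number of equations to be checked.

\begin{lem}\label{reduce}
For any potential and any $g\ge2$, the function $S_g$ has no negative powers of $\rho$ if its restriction to $c_0^0=c_0^1=0$ has none. That is, it suffices to consider the sums \eqref{tree} with all $k_j\ge1$.
\end{lem}

\begin{prf}
For fixed $J_\pm$, formula \eqref{airy} gives $z\p_\lambda c^a=c^a$, $z\p_sc^0=-sc^1$ and $z\p_sc^1=-c^0$. These linear Hamiltonian flows transport the graph \eqref{graphS}. Their Hamilton--Jacobi equations in genus $g\ge2$ are
\[
\frac{\p S_g}{\p\lambda}=-\sum_{k,a}c_{k+1}^a\frac{\p S_g}{\p c_k^a},\qquad
\frac{\p S_g}{\p s}=\sum_k\Big(s\,c_{k+1}^1\frac{\p S_g}{\p c_k^0}+c_{k+1}^0\frac{\p S_g}{\p c_k^1}\Big).
\]
There is no additive constant, by homogeneity. The function $S_g$ is even in $\rho$, and the two equations can be solved for $\p S_g/\p c_0^a$ with determinant $D$. The lemma follows by induction on the order in $c_0^0,c_0^1$.
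\end{prf}

We recall the Faber--Zagier relations \cite{PP}. Write $\{\sum a_kt^k\}_\kappa=\sum a_k\kappa_k$ with $\kappa_0=2g-2$, and put
\[
P(t)=1+p_3t+p_6t^2+\cdots,\qquad Q(t)=p_1+p_4t+p_7t^2+\cdots .
\]
For a partition $\sigma$ without parts congruent to $2$ modulo $3$, let ${\rm FZ}_{d,\sigma}$ be the part of degree $d$ of the coefficient of $p^\sigma$ in $\exp\big(-\{\log(PB_0-QB_1)\}_\kappa\big)$. The relations are the ${\rm FZ}_{d,\sigma}$ for which $g-1+|\sigma|-3d$ is negative and even.

\smallskip

\begin{prfn}{Corollary~\ref{cor-FZ}}
By Theorems~\ref{main} and~\ref{thm-tau}, we must find the admissible $F_g$ that are independent of $\lambda$, given $F_1=\dots=F_{g-1}=0$. The candidates correspond bijectively to the elements $\ell$ of the graded dual of $\C[\kappa_1,\kappa_2,\dots]$, by the formula
\[
F_g=\ell\Big(\exp\big(-\{\log(-q_1-q_2z-q_3z^2-\cdots)\}_\kappa\big)\Big).
\]
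At $c_0^0=c_0^1=0$ only the one-vertex tree contributes to $S_g$, because any other tree would have a leaf of genus zero. By homogeneity we may put $c^0=-zP(z)$ and $c^1=zQ(z)$. Then
\begin{align*}
S_g&=\sum_{y=\pm\rho}(2y)^{g-1}\,\ell\Big(\exp\big(-\{\log(Pb_0-Qb_1)\}_\kappa\big)\Big)\\
&=2^{g-1}\sum_{d,\sigma}\frac{\ell({\rm FZ}_{d,\sigma})}{576^{\,d-\sum\lfloor\sigma_j/3\rfloor}}\;p^\sigma\sum_{y=\pm\rho}y^{\,g-1+|\sigma|-3d}.
\end{align*}
By Lemma~\ref{reduce}, $F_g$ is admissible exactly when $\ell$ annihilates the relations.
\end{prfn}

\begin{prfn}{Proposition~\ref{families}}
(i) The double ramification hierarchy is an integrable deformation \cite{Bu}. For $w=\sum w_ae^{iax}$ its densities are
\[
h_d=\sum_{g,n}\frac{(-\e^2)^g}{n!}\sum_{a_1,\dots,a_n}\Big(\int_{{\rm DR}_g(-\sum a_j,\,a_1,\dots,a_n)}\lambda_g\Lambda\,\psi_0^d\Big)\prod_jw_{a_j}e^{ia_jx}.
\]
Put $h=-z+w+\sum_{d\ge0}(-z)^{-d-1}h_d$. The string equation gives $\p h/\p w=-h/z$. So each coefficient of $\e^{2g}$ in $h$ is $e^{-w/z}$ times a Laurent polynomial in $z$. The difference $h-\theta_1(\Phi(w);z)$ has zero variational derivative. By the argument of Lemma~\ref{closed} it is the total derivative of an expression of the same form. Hence $J(\Phi(w))=\int_\gamma h\,dx$.

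The class $\lambda_g$ vanishes outside compact type. On compact type one has ${\rm DR}_g=\Theta^g/g!$ \cite{Ha} and $\Theta^{g+1}=0$ (see \cite{CGJZ}), where
\[
\Theta=\frac12\sum_ja_j^2\psi_j-\frac12\sum_\delta a_\delta^2\,[\delta].
\]
Here $\delta$ runs over the boundary divisors, and $a_\delta$ is the sum of the $a_j$ on one side of the node. Define $h_\tau$ by replacing $(-1)^g{\rm DR}_g$ by $\tau^{-g}e^{-\tau\Theta}$ in $h$. At each order in $\e$ it is a polynomial in $1/\tau$ with constant term $h$.

The class $e^{-\tau\Theta}$ is a sum over trees, with $e^{-\tau a^2\psi/2}$ on the legs and
\[
\frac{1-e^{-\tau a^2(\psi+\psi')/2}}{\psi+\psi'}
\]
on the edges. The class $\lambda_g\Lambda$ is multiplicative over the vertices. This is Givental's tree formula for $I=e^{\tau z\p^2/2}$. Therefore, for each $x$, the series $e^{\tau z\p^2/2}h_\tau$ satisfies \eqref{graph} for the correlators \eqref{lambdag}, with $\e^2$ replaced by $\e^2/\tau$.

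At the critical point $x=0$ of a Morse curve, this series equals $\tau^{-1/2}J_\tau$, where
\[
J_\tau=\int_\gamma e^{-x^2/(2\tau z)}\,h_\tau\,dx
\]
is the Gaussian integral for the phase $w+x^2/(2\tau)$. By homogeneity, $J_\tau$ satisfies \eqref{graph} with the original $\e^2$. Its coefficients are polynomials in $1/\tau$ and $(w_{xx}+1/\tau)^{-1/2}$. So each coefficient of \eqref{graph} is an identity between algebraic functions of $\tau$ that are regular at $\tau=\infty$. Setting $1/\tau=0$ proves (i).

(ii) The equations of genus zero do not involve $F_1,F_2,\dots$, and they hold by Proposition~\ref{nec} applied to the trivial deformation. In genus one the sums vanish. For $g\ge2$ we may assume that all $k_j\ge1$, by Lemma~\ref{reduce}.

By \eqref{string}, the bound on the weight persists after the extension in $q_0$. So a correlator $\la\prod\tau_{d_j}\ra_h$ vanishes unless $\sum(d_j-1)\le h/3-3$. This is also true for $h=0$. Consider a nonzero term of a tree with $E$ edges, and let $d$ be the total degree in $\psi$ taken from the series $b_a$. Adding the inequalities over the $E+1$ vertices gives
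\[
d-3E\le g/3-3(E+1),\qquad\text{that is,}\qquad 3d\le g-9 .
\]
The power of $\rho$ in this term is at least $g-1-3d\ge8$.
\end{prfn}

\begin{emp}
Let us write out the first equation. Take
\[
F_1=\varphi(\lambda),\qquad F_2=\frac{\chi(\lambda)}{q_1^2}-\kappa(\lambda)\frac{q_2}{q_1^3},
\]
so that $\la\tau_0\ra_1=\varphi'$ and $\la\tau_2\ra_2=\kappa$. For $g=2$ and $n=0$ there are two trees. The one-vertex tree has the polar part $-5\kappa/(12\rho^2)$. The constant term of the edge factor is $1/(24\rho^2)$ for equal colours and $1/(4\rho^2)$ for opposite colours. So the tree with two vertices of genus one has the polar part $7\varphi'^2/(24\rho^2)$. We obtain
\[
\la\tau_2\ra_2=\frac7{10}\,\la\tau_0\ra_1^2 .
\]
This equation leaves $\varphi'$ and $\chi$ free, in agreement with the two functional parameters of \cite{Du}. For $\la\tau_0\ra_1=\int_{\M_{1,1}}\lambda_1=1/24$ it gives the Hodge integral $\int_{\M_{2,1}}\lambda_2\psi_1^2=7/5760$.
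\end{emp}

\end{document}
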